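\documentclass[reqno,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{rem}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\eps}{\varepsilon}
\newcommand{\En}{\mathcal E}
\newcommand{\G}{\mathcal G}
\newcommand{\Hr}{\mathcal H}
\newcommand{\Sd}{\dot{\bar\Sigma}}
\DeclareMathOperator{\dist}{dist}
\numberwithin{equation}{section}

\title[Thin-film equation with moving contact points]{Derivation of the thin-film equation with moving contact points from two-phase Stokes flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We derive the thin-film equation with Navier slip and a nonzero contact angle from the planar two-phase Stokes equations with surface tension and moving contact points. The result is global in time, covers all initial profiles of finite energy, and needs no assumption on the shape or topology of the liquid along the evolution. It applies to exact solutions and to time-discrete ones, and we prove that the latter always exist. As in the work of Friedrich and Kru\v{z}\'ik on viscoelastic plates, the dimension reduction rests on a mutual recovery sequence for energy and dissipation. A weak-strong uniqueness principle identifies the limit with the regular droplet solution of the free boundary problem as long as that solution exists.
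\end{abstract}

\maketitle

\section{Introduction}

The lubrication approximation is the basic dimension reduction in the theory of wetting. It replaces the free boundary problem for a thin viscous layer by one fourth-order equation for its height, see \cite{BEIMR,ODB}. One of its main uses is the description of spreading and sliding drops. There the liquid has to slip on the substrate, since otherwise a contact line cannot move at finite dissipation \cite{HS}. The formal expansion is most doubtful precisely at the contact line, where the height vanishes and the pressure is singular.

Rigorous results are available in two situations. For Darcy's law, Giacomelli and Otto \cite{GO} treated zero contact angle for solutions that are assumed to be smooth graphs, and Kn\"upfer and Masmoudi \cite{KM1,KM2} treated classical solutions with nonzero contact angle. See also \cite{MP} for positive films. For the Stokes equations, G\"unther and Prokert \cite{GP} justified the approximation for smooth films of strictly positive thickness. To our knowledge, no derivation has been given for Stokes flow with moving contact points. Already at fixed thickness, global regular solutions of such problems are known only near equilibrium, see e.g.\ \cite{GT}.

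In this paper we give such a derivation in two space dimensions. A liquid of thickness $\eps$, surrounded by a second viscous fluid, moves on a flat substrate with slip length $b\eps$ and Young angle $\alpha\eps$. As $\eps\to0$ we obtain
\begin{equation}\label{tfe}
\begin{cases}
\partial_th+\partial_x\big((\tfrac13h^3+bh^2)(\partial_x^3h+f)\big)=0&\text{in }\{h>0\},\\
|\partial_xh|=\alpha&\text{on }\partial\{h>0\},
\end{cases}
\end{equation}
where $f\in\R$ is a tangential body force. We prove two things: (1) globally in time, the flows converge along subsequences to weak solutions of \eqref{tfe}, and (2) these weak solutions coincide with the regular solution whenever there is one. See Theorems \ref{main1} and \ref{main2}.

The second statement depends on a suitable weak form of the contact angle condition. Otto \cite{Otto} constructed weak solutions with prescribed angle for the linear mobility. For other mobilities, \cite{BGK,Mellet} obtain solutions in which the angle enters in a weaker sense. The equation and the energy inequality alone do not determine the motion: a parabola with the wrong angle satisfies both when $f=0$. We derive an additional inequality from the Stokes system. It says that a wrong angle can only be sustained by a macroscopically invisible wetted layer, which both stores and dissipates energy.

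Our strategy comes from the derivation of viscoelastic von K\'arm\'an plates by Friedrich and Kru\v{z}\'ik \cite{FK}, which builds on the convergence theory for gradient flows in \cite{SS}. Their key step is to perturb an \emph{arbitrary} sequence of bounded energy by a competitor built on the sequence itself. The competitor is a mutual recovery sequence (a notion from \cite{MRS}) for the first-order change of the energy and for the dissipation. The weakly converging strain then enters only linearly, so that no strong convergence is needed.

We construct such competitors for the Stokes flow. The obvious candidate, a Poiseuille field, fails: it stretches the free surface and therefore feels wrinkles, overhangs, and small drops or bubbles, all of which may carry energy of leading order. Our field instead translates overhangs, changes the amplitude of wrinkles so as to compensate their stretching, and is almost rigid on small components, see Lemma \ref{recovery}. For the last property we adapt the shielding argument of DiPerna and Majda \cite{DM}. Unlike in \cite{FK}, we insert the competitor into the force balance rather than into the local slope, because no chain rule is available across contact points.

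Weak-strong uniqueness is proved by a relative energy method with defect terms, in the spirit of \cite{BDS}. We compare two profiles at points of equal cumulative mass, that is, through the monotone transport map familiar from the setting of \cite{Otto}. With this choice, a displacement of the contact points produces only quadratic errors.

We also state what is not proved. We do not construct exact solutions of the Stokes problem, only time-discrete solutions of arbitrary accuracy, and we do not develop a local existence theory for regular solutions of \eqref{tfe}. The viscosity of the surrounding fluid may tend to zero with $\eps$ but must be positive. Complete wetting and three space dimensions remain open.

The paper is organized in the following way. Section \ref{sec2} contains the model and the results, and Section \ref{sec3} collects preliminaries. In Section \ref{sec4} we study configurations of bounded energy. Section \ref{sec5} contains the mutual recovery sequence and the limit of the force balance. The main results are proved in Section \ref{sec6}.

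\section{The model and main results}\label{sec2}

\subsection{Notation}
Let $S=(0,1)$ be the substrate and $Q=S\times(0,1)$ the container, with points $p=(x,z)$. We write $e(v)$ for the symmetric gradient and $\nabla^\perp\psi=(\partial_z\psi,-\partial_x\psi)$. The indicator function of a set $A$ is $1_A$ and its Lebesgue measure is $|A|$. We fix $\alpha,b,M,T,\bar\nu>0$ and $f\in\R$. Throughout, $\eps>0$ is small, and constants $C$ are independent of $\eps$.

\subsection{The setting}\

\smallskip
\textbf{Energy:} Let $\mathscr S_\eps$ be the class of sets $E\subset Q$ of finite perimeter with $|E|=\eps M$. The wetted set $S_E\subset S$ is defined by the trace of $1_E$ on $\{z=0\}$. We put
\[
\En_\eps(E)=\frac1{\eps^2}\Big({\rm Per}(E;\{z>0\})-\cos(\alpha\eps)|S_E|\Big),\qquad
\phi_\eps(E)=\En_\eps(E)-\frac f\eps\int_Ex .
\]
Thus the top and the side walls are non-wetting.

\smallskip
\textbf{Dissipation:} Let $\mathcal V$ be the space of divergence-free $v\in H^1(Q;\R^2)$ with $v_2=0$ on the substrate and $v=0$ on the other three sides. The fields $\nabla^\perp\psi$, with $\psi\in C_c^\infty(S\times(-1,1))$ odd in $z$, form a dense subspace $\mathcal V_\infty$. The viscosity is $\mu_E=1$ on $E$ and $\mu_E=\nu_\eps$ outside, where $\eps\le\nu_\eps\le\bar\nu$. We set
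\[
(v,X)_E=2\eps\int_Q\mu_E\,e(v):e(X)+\frac1b\int_Sv_1(x,0)X_1(x,0)\,dx,\qquad\|v\|_E^2=(v,v)_E .
\]
Since $\int|\nabla v|^2=2\int|e(v)|^2$ on $\mathcal V$, we have
\begin{equation}\label{korn}
\|v\|_{H^1(Q)}\le C\eps^{-1}\|v\|_E .
\end{equation}

\smallskip
\textbf{Stokes flow in 2D:} Let $D\phi_\eps(E)[X]$ be the derivative of $\phi_\eps$ along the flow of $X\in\mathcal V_\infty$. We call $v\in\mathcal V$ the \emph{Stokes velocity} of $E$ if
\begin{equation}\label{stokes}
(v,X)_E+D\phi_\eps(E)[X]=0\qquad\text{for all }X\in\mathcal V_\infty .
\end{equation}
This is the weak form of the two-phase Stokes system with surface tension $\eps^{-3}$, body force $\eps^{-2}f1_E(1,0)$, the Navier condition $v_1=2b\eps\mu_Ee_{12}(v)$, and contact angle $\alpha\eps$. The powers of $\eps$ correspond to the slow time scale of lubrication theory. The liquid is transported by $v$.

\begin{definition}[$\eta$-solutions]\label{etasol}
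Let $\eta\ge0$ and $E^0\in\mathscr S_\eps$. A measurable map $(E,v):[0,T)\to\mathscr S_\eps\times\mathcal V$ is an \emph{$\eta$-solution} with datum $E^0$ if $v(t)$ is the Stokes velocity of $E(t)$ for a.e.\ $t$ and if, for all $t$ and all $\xi\in C^2(\bar Q)$,
\begin{gather}
\phi_\eps(E(t))+\int_0^t\|v\|_E^2\le\phi_\eps(E^0)+\eta,\label{en}\\
\frac1\eps\Big|\int_{E(t)}\xi-\int_{E^0}\xi-\int_0^t\int_Ev\cdot\nabla\xi\Big|\le\eta\|\xi\|_{C^2}.\label{tr}
\end{gather}
It is \emph{time-discrete} if $[0,T)$ is a countable union of intervals on which $(E,v)$ is constant.
\end{definition}

For $\eta=0$ these are the weak solutions of the free boundary problem with energy inequality. They include the classical solutions.

\smallskip
\textbf{Thin-film equation in 1D:} Let $\mathscr S_0=\{h\in H_0^1(S):h\ge0,\ \int_Sh=M\}$. For $h\in\mathscr S_0$ we write $P=\{h>0\}$ and
\[
\En_0(h)=\frac12\int_P(h'^2+\alpha^2),\qquad\phi_0(h)=\En_0(h)-f\int_Sxh .
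\]
If $h\in H^3_{\rm loc}(P)$, we define, with $m(h)=\frac13h^3+bh^2$,
\begin{gather*}
J[h]=1_P\,m(h)(h'''+f),\qquad\mathcal D(h)=\int_Pm(h)(h'''+f)^2,\\
\Sigma[h]=hh''+\tfrac12(\alpha^2-h'^2)\quad\text{on }P .
\end{gather*}
Here $\Sigma[h]$ is the horizontal force carried by the film, measured relative to the dry substrate. The contact angle condition says that it vanishes at contact points. Let
\begin{gather*}
\mathcal A(h)=\{\Sigma\in H^1(S):\Sigma=\Sigma[h]\text{ on }P\},\qquad N_\Sigma=\{h=0,\ \Sigma\ne0\},\\
\mathcal Y_\lambda(h)=\inf_{\Sigma\in\mathcal A(h)}\Big(\lambda\frac{\alpha^2}2|N_\Sigma|+b\int_{\{h=0\}}\Sigma'^2\Big),\qquad\inf\emptyset=\infty .
\end{gather*}
If $\Sigma[h]$, extended by zero, lies in $H^1(S)$, then $\mathcal Y_\lambda(h)=0$.

\begin{definition}[Weak solutions]\label{weak}
A function $h\in C([0,T]\times\bar S)$, with $h(t)\in\mathscr S_0$ bounded in $H^1(S)$, is a \emph{weak solution} of \eqref{tfe} if there are nonnegative $\omega_1\in L^\infty(0,T)$ and $\omega_2\in L^1(0,T)$ such that, for a.e.\ $t$, we have $h(t)\in H^3_{\rm loc}(\{h(t)>0\})$ and
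\begin{itemize}
\item[(i)] $\int_S(h(t)-h(0))\xi=\int_0^t\int_SJ[h]\xi'$ for all $\xi\in C^2(\bar S)$,
\item[(ii)] $\phi_0(h(t))+\omega_1(t)+\int_0^t(\mathcal D(h)+\omega_2)\le\phi_0(h(0))$,
\item[(iii)] $\mathcal Y_\lambda(h(t))\le\lambda\omega_1(t)+\omega_2(t)$ for all $\lambda\in\N$.
\end{itemize}
\end{definition}

\begin{definition}[Regular droplets]
Let $x_\pm\in C^1([0,T];S)$ with $x_-<x_+$, and let $\mathcal O=\{(t,y):0\le t\le T,\ x_-(t)<y<x_+(t)\}$. A \emph{regular droplet} is a function $\bar h$ of mass $M$, smooth and positive in $\mathcal O$ and zero outside, which solves the differential equation in \eqref{tfe} and has the following properties. The functions $\bar h$ and $\bar h'$ extend continuously to $\bar{\mathcal O}$, with $\bar h=0$ and $\bar h'=\mp\alpha$ at $x_\pm$. The mean velocity $\bar u=J[\bar h]/\bar h$ is Lipschitz on $\bar{\mathcal O}$, with $\bar u=\dot x_\pm$ at $x_\pm$.
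\end{definition}

\subsection{Main results}
We write $E_\eps\to h$ if $\eps^{-1}|E_\eps\triangle\{0<z<\eps h(x)\}|\to0$.

\begin{proposition}[Time-discrete solutions in the 2D setting]\label{exist}
For all $E^0\in\mathscr S_\eps$ and $\eta>0$ there exists a time-discrete $\eta$-solution with datum $E^0$.
\end{proposition}

\begin{theorem}[Passage from 2D to 1D]\label{main1}
Let $h_0\in\mathscr S_0$, and let $E^0_\eps\to h_0$ with $\En_\eps(E^0_\eps)\to\En_0(h_0)$. Let $(E_\eps,v_\eps)$ be $\eta_\eps$-solutions with these data, where $0\le\eta_\eps\to0$. Then there are a subsequence and a weak solution $h$ of \eqref{tfe} with $h(0)=h_0$ such that $E_\eps(t)\to h(t)$ for all $t\in[0,T)$.
\end{theorem}

The data $E^0_\eps=\{0<z<\eps h_0\}$ are admissible. In particular, weak solutions exist for every $h_0\in\mathscr S_0$ and every $T$.

\begin{theorem}[Weak-strong uniqueness in the 1D setting]\label{main2}
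If $\bar h$ is a regular droplet and $h$ is a weak solution with $h(0)=\bar h(0)$, then $h=\bar h$.
\end{theorem}

\begin{corollary}[Convergence to regular droplets]\label{cor}
In Theorem \ref{main1}, suppose that $h_0=\bar h(0)$ for a regular droplet $\bar h$. Then, without passing to a subsequence, we have for all $t\in[0,T)$
\[
E_\eps(t)\to\bar h(t),\qquad\En_\eps(E_\eps(t))\to\En_0(\bar h(t)),\qquad\big|S_{E_\eps(t)}\triangle(x_-(t),x_+(t))\big|\to0 .
\]
\end{corollary}

\begin{rem}[Sliding drops]
Regular droplets may have the logarithmic singularity of $\bar h''$ that is typical of moving contact points. We refer to \cite{Kn} for the classical theory with purely quadratic mobility. Here is an example for \eqref{tfe} with small $f\neq0$.

Let $h_*=\alpha(\ell^2-y^2)/(2\ell)$ on $(-\ell,\ell)$, where $\ell<\frac12$. For $h=h_*+w$ with $|w|\le h_*/2$, set $r=Vh/m(h)-f$, where $V\in\R$ is chosen so that $\int rh_*=0$. Then $|r|\le C|f|/h_*$. By the orthogonality, $\tilde w'''=r$ has a solution with $\tilde w=\tilde w'=0$ at $\pm\ell$, and $|\tilde w|\le C|f|h_*$. The same estimates for differences show that $w\mapsto\tilde w$ is a contraction for the norm $\sup|w|/h_*$. Its fixed point is a traveling wave with $\bar u\equiv V\ne0$. This is a regular droplet as long as its support stays inside $S$.
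\end{rem}

\section{Preliminaries: Planar curves and partitions of unity}\label{sec3}

\subsection{Decomposition of the interface}
Let $E\in\mathscr S_\eps$. The reduced boundary of $E\cup\{z<0\}$ over $\bar S$ consists of $\partial^*E\cap\{z>0\}$ and the dry set $(S\setminus S_E)\times\{0\}$. Suitably oriented, it is an integral $1$-current with boundary $\delta_{(1,0)}-\delta_{(0,0)}$. By \cite[4.2.25]{Fed}, such a current is a sum, with additive lengths, of one injective Lipschitz arc $\gamma$ and at most countably many closed curves $\gamma^j$. We call $\gamma$ the \emph{main curve} and the $\gamma^j$ the \emph{loops}.

We use arclength parametrizations and extend $\gamma$ to $\R$ along the $x$-axis. If $\ell_j$ is the length of $\gamma^j$, then
\begin{equation}\label{excess}
\int_\R(1-\gamma_1')\,ds+\sum_j\ell_j+(1-\cos\alpha\eps)|S_E|=\eps^2\En_\eps(E).
\end{equation}
Accordingly,
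\begin{equation}\label{var}
\begin{split}
D\phi_\eps(E)[X]={}&\frac1{\eps^2}\int\gamma'\cdot(X\circ\gamma)'+\frac1{\eps^2}\sum_j\int(\gamma^j)'\cdot(X\circ\gamma^j)'\\
&-\frac{1-\cos\alpha\eps}{\eps^2}\int_{S\setminus S_E}\partial_xX_1(x,0)\,dx-\frac f\eps\int_EX_1 .
\end{split}
\end{equation}
We call $X=\nabla^\perp\psi$ \emph{admissible} if $\psi\in C^{1,1}(\bar Q)$ vanishes on the substrate and near the other three sides. Reflecting $\psi$ oddly and mollifying gives fields in $\mathcal V_\infty$ which converge to $X$ uniformly and in $H^1$, with bounded Lipschitz constants. Hence \eqref{stokes}, with $D\phi_\eps$ given by \eqref{var}, holds for all admissible $X$.

\subsection{Whitney partitions}
Let $\Gamma\neq\emptyset$ be closed, $d=\dist(\cdot,\Gamma)$, and $0<\theta\le\frac1{10}$. There is a smooth partition of unity $(\varphi_i)$ on $\bar Q\setminus\Gamma$ with supports in balls $B(p_i,\theta d(p_i))$, where $p_i=(x_i,z_i)\in\bar Q$. The balls have bounded overlap and $|\nabla^k\varphi_i|\le C_k(\theta d)^{-k}$, with constants independent of $\theta$ and $\Gamma$, cf.\ \cite[Chapter VI]{Stein}. We call this a \emph{$\theta$-partition}.

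\section{Properties of configurations with bounded energy}\label{sec4}

In this section $E\in\mathscr S_\eps$ satisfies $\En_\eps(E)\le C$.

\begin{lemma}[Lipschitz approximation]\label{lip}
There are a closed set $\G\subset\R$ and a $3\sqrt\eps$-Lipschitz function $H\ge0$, affine on the components of $\R\setminus\G$ and zero outside $[-C\eps,1+C\eps]$, with the following properties. Let $\Gamma=\{(x,H(x)):x\in\G\}$ and $d=\dist(\cdot,\Gamma)$.
\begin{itemize}
\item[(i)] $|\R\setminus\G|\le C\eps$, $\Gamma\subset\gamma(\R)$, and $|z-H(x)|\le6\sqrt\eps\dist(x,\G)$ on $\gamma(\R)$.
\item[(ii)] The loops do not meet $\G\times\R$. Their total length in $B(p,d(p))$ is at most $3\eps d(p)$ for every $p$.
\item[(iii)] $\frac{1-2\eps}2\int_\R H'^2+(1-\cos\alpha\eps)|S_E|\le\eps^2\En_\eps(E)$. In particular, $H\le C\eps$.
\item[(iv)] $|E\triangle E_H|\le C\eps^{5/2}$, where $E_H=Q\cap\{z<H(x)\}$.
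\item[(v)] The set $Z=\{x\in\G\cap S:H(x)=0\}$ satisfies $|Z\cap S_E|=0$ and $|S\setminus(S_E\cup Z)|\le C\eps$.
\end{itemize}
\end{lemma}

\begin{proof}
Project the measure $(1-\gamma_1')\,ds$ on the main curve and the length measure of the loops to the $x$-axis, and call the sum $\mathfrak e$. By \eqref{excess}, $\mathfrak e(\R)\le C\eps^2$. The set
\[
\G=\{x:\ \mathfrak e((x-r,x+r))\le\eps r\ \text{ for all }r>0\}
\]
is closed and contains all $x$ with $\dist(x,S)\ge C\eps$. The weak maximal inequality gives $|\R\setminus\G|\le C\eps$.

Let $\gamma_1(s_0)\in\G$, and consider the arc between $s_0$ and $s$, of length $\ell$. Taking $r=2\ell$, we see that on this arc $\frac12\int\gamma_2'^2\le\int(1-\gamma_1')\le2\eps\ell$. Therefore
\begin{equation}\label{cone}
\frac{\gamma_1(s)-\gamma_1(s_0)}{s-s_0}\ge1-2\eps,\qquad|\gamma_2(s)-\gamma_2(s_0)|\le3\sqrt\eps\,|\gamma_1(s)-\gamma_1(s_0)| .
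\end{equation}
Hence $\gamma$ has exactly one point $(x,H(x))$ above each $x\in\G$. We extend $H$ affinely, and (i) follows.

A loop of length $\ell_j$ through a point above $x\in\G$ would violate the definition of $\G$ for $r=\ell_j$. The second claim in (ii) follows by taking $r=3d(p)$ at a point of $\Gamma$ nearest to $p$.

For $x<x'$ in $\G$, \eqref{cone} and the Cauchy-Schwarz inequality give
\[
(1-2\eps)\frac{(H(x')-H(x))^2}{x'-x}\le\int\gamma_2'^2,
\]
where the integral is over the connecting arc. Summing over finer and finer partitions with nodes in $\G$ and using \eqref{excess}, we obtain (iii).

Up to signs, $1_E-1_{\{0<z<H\}}$ is the sum of the winding numbers of the loops and of the closed curve formed by $\gamma$ and the graph of $H$. The former vanish outside a set of area $C(\sum\ell_j)^2\le C\eps^4$. The latter vanishes outside $\{|z-H(x)|\le6\sqrt\eps\dist(x,\G)\}$, which has area at most $C\eps^{5/2}$. This gives (iv). Finally, by (i) and (ii), a.e.\ $x\in\G\cap S$ is dry if and only if $H(x)=0$. This proves (v).
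\end{proof}

For $v\in\mathcal V$ we define the slip velocity and the rescaled shear stress by
\begin{equation}\label{wtau}
w(x)=v_1(x,0),\qquad\tau(x,\zeta)=2\eps\,(1_Ee_{12}(v))(x,\eps\zeta).
\end{equation}
They satisfy
\begin{equation}\label{lower}
\iint\tau^2\,d\zeta\,dx+\frac1b\int_Sw^2\le\|v\|_E^2 .
\end{equation}

\begin{lemma}[Mass flux]\label{flux}
Let $\tilde h=H/\eps$. For $v\in\mathcal V$ and $\xi\in C^1(\bar S)$ we have
\[
\Big|\frac1\eps\int_Ev_1\xi-\int_S\Big(\tilde hw+\int_0^{\tilde h}(\tilde h-\zeta)\tau\,d\zeta\Big)\xi\,dx\Big|\le C\eps^{1/4}\|\xi\|_{C^1}\|v\|_E .
\]
In particular, $\eps^{-1}|\int_Ev_1\xi|\le C\|\xi\|_{C^1}\|v\|_E$.
\end{lemma}

\begin{proof}
Assume $\|v\|_E=\|\xi\|_{C^1}=1$. By Lemma \ref{lip}(iv), \eqref{korn}, and $H^1\subset L^{10}$, replacing $E$ by $E_H$ in the first integral costs at most $C\eps^{-1}\eps^{9/4}\eps^{-1}$. We write $\partial_zv_1=2e_{12}(v)-\partial_xv_2$ and integrate by parts to get
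\[
\int_{E_H}v_1\xi=\int_SHw\xi+\int_{E_H}2(H-z)e_{12}(v)\xi+\int_{E_H}v_2\big(H'\xi+(H-z)\xi'\big).
\]
The set $E_H\setminus E$ contributes at most $C\eps^{5/4}$ to the second term. Since $v_2=0$ on the substrate, $\|v_2\|_{L^2(E_H)}\le C\eps\|\nabla v\|_{L^2}\le C$. Thus the last term is at most $C\eps^{3/2}$. Dividing by $\eps$ proves the lemma.
\end{proof}

\section{Relation between the 2D and the 1D setting}\label{sec5}

Let $E_\eps\in\mathscr S_\eps$ be any sequence with $\En_\eps(E_\eps)\le C$. We use the objects of Lemma \ref{lip} without an index $\eps$. After passing to a subsequence,
\begin{equation}\label{standing}
H/\eps\to h\ \text{ uniformly and weakly in }H^1,\qquad1_Z\overset*\rightharpoonup\varrho\ \text{ in }L^\infty(S).
\end{equation}
Then $h\in\mathscr S_0$, $E_\eps\to h$, and $\varrho=0$ on $P=\{h>0\}$. Lemma \ref{lip}(iii),(v) gives
\begin{equation}\label{liminf}
\liminf_{\eps\to0}\En_\eps(E_\eps)\ge\En_0(h)+\frac{\alpha^2}2\int_{\{h=0\}}(1-\varrho).
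\end{equation}

\subsection{Mutual recovery sequences}
Let $I\neq\emptyset$ be a finite union of open intervals whose closures are disjoint and lie in $P$. We fix
\[
g,a\in C_c^\infty(I),\qquad g_0\in C_c^\infty(S)\qquad\text{with}\qquad\int_S(g+g_0\varrho)=0,
\]
and set $U(x)=\int_0^x(g+g_0\varrho)$. We also fix $\kappa\in C^\infty([0,\infty))$ vanishing on $[\zeta_0,\infty)$, where $0<\zeta_0<\min_{\bar I}h$. Our aim is to realize the horizontal velocity $U(x)+a(x)\kappa'(z/\eps)$.

\begin{lemma}[Mutual recovery sequence]\label{recovery}
There are admissible fields $X_\eps$ with the following properties.

{\rm(i)} (Energy) $D\phi_\eps(E_\eps)[X_\eps]$ converges to
\[
-\int_S\Big(\tfrac32gh'^2+g'hh'-\tfrac{\alpha^2}2g-\kappa(0)a''h'\Big)-f\int_S\big(Uh-\kappa(0)a\big).
\]

{\rm(ii)} (Dissipation) $X_{\eps,1}(\cdot,0)\to U+\kappa'(0)a$ uniformly. Moreover, uniformly in $Q$,
\[
e_{11}(X_\eps)=-e_{22}(X_\eps)=O(1),\qquad e_{12}(X_\eps)=\frac1{2\eps}\Psi_\eps(x,z/\eps)+O(1),
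\]
where the $\Psi_\eps$ are supported in a fixed compact subset of $\{0\le\zeta<h(x)\}$ and $\Psi_\eps\to a\kappa''$ in $L^2$.
\end{lemma}

\begin{proof}
We prescribe the field on the main curve (Step 1), extend it (Step 2), add the shear flow (Step 3), and shield the loops (Step 4). In Step 5 we compute the first variation.

\emph{Step 1: Values on the main curve.} Fix $g_1\in C_c^\infty(I)$ with $\int g_1=1$, and let
\[
n=-\tfrac32gh'-g'h+\kappa(0)a''\in L^2(S).
\]
We define $U_\eps,V_\eps,R_\eps$, vanishing at $x=0$, by
\begin{equation}\label{UVR}
U_\eps'=1_\G g_\eps+1_Zg_0,\qquad V_\eps'=1_\G\big(\tfrac12g_\eps H'+\eps n_\eps\big),\qquad R_\eps'=-V_\eps-U_\eps'H .
\end{equation}
Here $g_\eps=g+c_\eps g_1$, where $c_\eps\to0$ is chosen so that $U_\eps(1)=0$. The function $n_\eps$ is $n1_{\{|n|\le1/\eps\}}$ plus a correction which is affine on each component of $I$ and zero elsewhere.

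Note that $U_\eps'H=1_\G g_\eps H$. If the correction tends to zero, \eqref{standing} gives
\begin{equation}\label{UVRlim}
U_\eps\to U,\qquad V_\eps/\eps\to-gh+\kappa(0)a',\qquad R_\eps/\eps\to-\kappa(0)a\qquad\text{uniformly}.
\end{equation}
We choose the correction so that $V_\eps=R_\eps=0$ outside $I$. On each component this is a linear system for two coefficients. After division by $\eps$, its matrix tends to an invertible moment matrix. Its right-hand side tends to zero, since the last two limits in \eqref{UVRlim} vanish on $\partial I$. Hence the correction exists and tends to zero.

The functions $U_\eps$ and $V_\eps$ are uniformly Lipschitz and supported in a fixed compact subset of $S$. They are constant on the components of $\R\setminus\G$.

\emph{Step 2: Extension.} For $y\in\R$ consider the affine function
\[
\Pi_y(x,z)=U_\eps(y)z+R_\eps(y)-V_\eps(y)(x-y).
\]
Then $\nabla^\perp\Pi_y=(U_\eps(y),V_\eps(y))$ and, by \eqref{UVR},
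\begin{equation}\label{jet}
\partial_y\Pi_y(x,z)=U_\eps'(y)(z-H(y))-V_\eps'(y)(x-y).
\end{equation}
In particular, $\Pi_y$ is the same for all $y$ in a component of $\R\setminus\G$. With a $\frac1{10}$-partition we put $\psi^1=\sum_i\varphi_i\Pi_{x_i}$ on $\bar Q\setminus\Gamma$, and $\psi^1(p)=\Pi_x(p)$ for $p=(x,z)\in\Gamma$.

We have $|z-H(x)|\le2d(p)$, and $|x_i-x|\le d(p)$ whenever $p\in{\rm supp}\,\varphi_i$. Thus \eqref{jet} yields, at $p=(x,z)\notin\Gamma$,
\begin{equation}\label{wh}
\begin{gathered}
|\psi^1(p)-\Pi_x(p)|\le Cd^2,\qquad|\nabla^\perp\psi^1(p)-(U_\eps,V_\eps)(x)|\le Cd,\\
|\nabla^2\psi^1|\le C,\qquad|\nabla^3\psi^1|\le C/d .
\end{gathered}
\end{equation}
As in Whitney's extension theorem, \eqref{jet} and \eqref{wh} show that $\psi^1\in C^{1,1}(\bar Q)$.

Let $p\in\gamma(\R)\setminus\Gamma$. Then $d(p)\le2\dist(x,\G)$ by Lemma \ref{lip}(i). Every ball of the partition that meets $B(p,d(p)/10)$ has $|x_i-x|\le\frac29d(p)<\dist(x,\G)$. Consequently,
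\begin{equation}\label{affine}
\psi^1=\Pi_x\quad\text{on }B(p,d(p)/10)\cap\bar Q .
\end{equation}
Let $\chi=\chi(z)$ be a fixed cutoff, equal to $1$ near $z=0$. We take its support so small that $\chi\psi^1$ vanishes near the top and the side walls.

\emph{Step 3: Shear flow and boundary condition.} Let $I'$ be an open neighborhood of $\bar I$ with $h>\zeta_0$ on its closure. By \eqref{excess} there is an open set $A\subset\R$ with $|A|\le C\eps$ which contains $z/\eps$ for all points $(x,z)$ on loops. Define $\kappa_\eps$ by $\kappa_\eps''=1_{\R\setminus A}\kappa''$ and $\kappa_\eps=0$ on $[\zeta_0,\infty)$. Then $\kappa_\eps\to\kappa$ in $H^2$, with bounded second derivatives. In the same way, starting from a fixed function with value $1$ at the origin and normalizing, we obtain $\kappa^0_\eps$ with $\kappa^0_\eps(0)=1$. We set
\begin{gather*}
a_\eps(x)=\eps^{-1}\psi^1(x,0)+\kappa_\eps(0)a(x),\\
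\psi^2=\chi\psi^1+\eps a(x)\kappa_\eps(z/\eps)-\eps a_\eps(x)\kappa^0_\eps(z/\eps),
\end{gather*}
so that $\psi^2(x,0)=0$.

Since $\Pi_y=U_\eps(y)z$ for $y\notin I$ and $d(x,0)\le C\eps$, the function $a_\eps$ is supported in $I'$. On $I'\times[0,\eps\zeta_0]$, both $d$ and the distance to the main curve are comparable to $\eps$. Hence \eqref{UVRlim} and \eqref{wh} give
\[
a_\eps\to0\ \text{ uniformly},\qquad|a_\eps'|+\eps|a_\eps''|+\eps^2|a_\eps'''|\le C .
\]
With $\Psi_\eps=a\kappa_\eps''-a_\eps(\kappa_\eps^0)''$ we can therefore write
\begin{equation}\label{sigma}
\partial_{xz}\psi^2=\sigma_1,\qquad(\partial_{zz}-\partial_{xx})\psi^2=\sigma_2+\eps^{-1}\Psi_\eps(x,z/\eps),
\end{equation}
where $|\sigma_k|\le C$ and $|\nabla\sigma_k|\le C/d$ on $\bar Q\setminus\Gamma$. The term with $\Psi_\eps$ vanishes near the loops.

\emph{Step 4: Shielding of the loops.} Take a $\sqrt\eps$-partition $(\tilde\varphi_i)$ with balls $B_i$, centers $p_i$, and radii $r_i=\sqrt\eps\,d(p_i)$. On $B_i$ we use the coordinate $\hat x=x-x_i$. We put $\hat z=z$ if $B_i$ meets $\{z=0\}$, and $\hat z=z-z_i$ otherwise.

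By Lemma \ref{lip}(ii) there is an open set $A_i\subset\R$ with $|A_i|\le C\sqrt\eps\,r_i$ which contains the values of $\hat x+\hat z$, $\hat x-\hat z$, and $\hat z$ at all points of loops in $B_i$. Let $W_i''=1_{A_i}$ with $W_i(0)=W_i'(0)=0$, and set
\[
c_i=-\tfrac12\sigma_1(p_i)\big(W_i(\hat x+\hat z)-W_i(\hat x-\hat z)\big)-\sigma_2(p_i)W_i(\hat z),\qquad c=\sum_i\tilde\varphi_ic_i .
\]
On $B_i$ we have $|c_i|\le C\sqrt\eps\,r_i^2$, $|\nabla c_i|\le C\sqrt\eps\,r_i$, and $|\nabla^2c_i|\le C$. Thus $|c|\le Cd^2$, $|\nabla c|\le C\eps d$, and $|\nabla^2c|\le C$. Hence $c$ extends to a function in $C^{1,1}(\bar Q)$ which vanishes on $\Gamma$ together with its gradient.

By the choice of $\hat z$, the function $c$ vanishes on the substrate. It also vanishes near the other three sides and, by \eqref{affine}, near $\gamma(\R)\setminus\Gamma$, because $\sigma_k(p_i)=0$ for all balls involved. So $X_\eps=\nabla^\perp(\psi^2+c)$ is admissible, and
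\begin{equation}\label{oncurve}
X_\eps(x,z)=(U_\eps(x),V_\eps(x))\qquad\text{on the main curve}.
\end{equation}
Near the loops in $B_i$ we have $\partial_{xz}c_i=-\sigma_1(p_i)$ and $(\partial_{zz}-\partial_{xx})c_i=-\sigma_2(p_i)$. Moreover, $|\sigma_k-\sigma_k(p_i)|\le C\sqrt\eps$ on $B_i$, and the terms with derivatives of $\tilde\varphi_i$ are $O(\sqrt\eps)$. In view of \eqref{sigma}, $X_\eps$ is $C^1$ near the loops and
\begin{equation}\label{onloops}
|e(X_\eps)|\le C\sqrt\eps\qquad\text{on the loops}.
\end{equation}
Finally, \eqref{wh} gives $X_{\eps,1}(x,\eps\zeta)\to U+a\kappa'(\zeta)$ uniformly for bounded $\zeta$. Together with \eqref{sigma}, this proves (ii).

\emph{Step 5: The first variation.} We treat the four terms in \eqref{var}. By \eqref{oncurve}, $X_\eps\circ\gamma$ is locally constant outside $\gamma^{-1}(\Gamma)$. By \eqref{cone}, $\gamma_1$ maps $\gamma^{-1}(\Gamma)$ onto $\G$ in a bi-Lipschitz way. We use $\int_\G U_\eps'=0$, the fact that $H'=0$ a.e.\ on $Z$, and $H'^2\le9\eps$ to get
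\begin{align*}
\int\gamma'\cdot(X_\eps\circ\gamma)'&=\int_\G\frac{U_\eps'+H'V_\eps'}{\sqrt{1+H'^2}}=\int_\G\Big(-\tfrac12g_\eps H'^2+H'V_\eps'\Big)+O(\eps^3)\\
&=\eps\int_\G n_\eps H'+O(\eps^3).
\end{align*}
The terms quadratic in $H'$ have cancelled. Hence weak convergence suffices, and the first term in \eqref{var} tends to $\int nh'$.

The second term is $O(\sqrt\eps)$ by \eqref{excess} and \eqref{onloops}. For the third term, the part of the dry set that lies on loops contributes $O(\eps^2)$. The part that lies on the main curve contains $Z$ and avoids $I$, and there $\partial_xX_{\eps,1}=U_\eps'$ a.e. So the third term tends to $-\frac{\alpha^2}2\int g_0\varrho=\frac{\alpha^2}2\int g$. Since $X_\eps$ is bounded, Lemma \ref{lip}(iv) shows that the last term tends to $-f\int_S\int_0^h(U+a\kappa')\,d\zeta\,dx$. The sum of these limits is the one claimed in (i).
\end{proof}

\subsection{Limit of the force balance}

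\begin{theorem}[Identification of the flux and lower bounds]\label{static}
Assume \eqref{standing}, and suppose that the $E_\eps$ have Stokes velocities $v_\eps$ with $\|v_\eps\|_{E_\eps}\le C$. Then $h\in H^3_{\rm loc}(P)$, and there is $\Sigma\in\mathcal A(h)$ such that
\begin{itemize}
\item[(i)] $\liminf\En_\eps(E_\eps)\ge\En_0(h)+\frac{\alpha^2}2|N_\Sigma|$,
\item[(ii)] $\liminf\|v_\eps\|^2_{E_\eps}\ge\mathcal D(h)+b\int_{\{h=0\}}\Sigma'^2$,
\item[(iii)] $\eps^{-1}\int_{E_\eps}v_{\eps,1}\xi\to\int_SJ[h]\xi$ for all $\xi\in C^1(\bar S)$.
\end{itemize}
\end{theorem}

\begin{proof}
We pass to a subsequence along which the lower limit in (ii) is attained and the quantities \eqref{wtau} converge weakly in $L^2$ to limits $w$ and $\tau$. We test \eqref{stokes} with the fields of Lemma \ref{recovery}. The $O(1)$ part of $e(X_\eps)$ contributes $O(\sqrt\eps)$. On the support of $\Psi_\eps$, the rescaled complement of $E_\eps$ has vanishing measure. We obtain
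\begin{equation}\label{balance}
\begin{split}
&\iint\tau a\kappa''+\frac1b\int_Sw\,(U+\kappa'(0)a)\\
&\qquad=\int_S\Big(\tfrac32gh'^2+g'hh'-\tfrac{\alpha^2}2g-\kappa(0)a''h'\Big)+f\int_S(Uh-\kappa(0)a).
\end{split}
\end{equation}

First let $g=g_0=0$. Since $\kappa'(0)=-\int\kappa''$ and $\kappa(0)=\int\zeta\kappa''$, this reads
\[
\iint a\kappa''\Big(\tau-\frac wb\Big)=-\Big(\int\zeta\kappa''\,d\zeta\Big)\langle h'''+f,a\rangle .
\]
As $I$, $a$, and $\kappa''$ are arbitrary, we get $h\in H^3_{\rm loc}(P)$ and $\tau=w/b-\zeta(h'''+f)$ a.e.\ in $\{0<\zeta<h\}$.

Next let $a=0$, and let $\Sigma$ be a primitive of $w/b-fh$. Then \eqref{balance} becomes
\[
\int_Sg\,(\Sigma-\Sigma[h])+\int_Sg_0\varrho\,\Sigma=0\qquad\text{whenever}\quad\int_S(g+g_0\varrho)=0 .
\]
After adding a constant to $\Sigma$, we conclude that $\Sigma=\Sigma[h]$ on $P$ and $\varrho\Sigma=0$ a.e. Now (i) follows from \eqref{liminf}.

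Since $\Sigma[h]'=hh'''$, we find $w=bh(h'''+f)$ and $\tau=(h-\zeta)(h'''+f)$ over $P$, while $w=b\Sigma'$ on $\{h=0\}$. Inserting this in \eqref{lower} and in Lemma \ref{flux} gives (ii) and (iii). The limit in (iii) depends only on $h$, and the argument applies to every subsequence. Hence (iii) holds for the whole sequence.
\end{proof}

\section{Proof of the main results}\label{sec6}

\subsection{Time-discrete solutions and passage from 2D to 1D}

The scheme alternates a penalized minimization, in the spirit of Ekeland's principle \cite{Ek}, with an explicit step.

\begin{proof}[Proof of Proposition \ref{exist}]
Let $\Lambda=(\phi_\eps(E^0)+|f|M+\eta)/\eta$. Suppose that $(E,v)$ is given on $[0,t_*)$. For $t\le t_*$ and $F\in\mathscr S_\eps$, let $r(t,F)$ be the supremum over $\|\xi\|_{C^2}\le1$ of the left-hand side of \eqref{tr}, with $F$ in place of $E(t)$. We put
\[
\Theta(t,F)=\phi_\eps(F)+\int_0^t\|v\|_E^2+\Lambda r(t,F).
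\]
Up to a constant, $\eps^2\En_\eps(F)$ is a convex combination of ${\rm Per}(F;\{z>0\})$ and the perimeter of $F\cup\{z<0\}$ in a neighborhood of $\bar Q$. It is therefore lower semicontinuous in $L^1$, and $\Theta(t,\cdot)$ attains its minimum $\theta(t)$. If $\int_0^{t_*}\|v\|_E^2<\infty$, then $\theta$ is continuous on $[0,t_*]$.

Consider all pairs $(E,v)$, defined on some $[0,t_*)\subset[0,T)$ and constant on each of countably many intervals covering it, such that $v$ is the Stokes velocity of $E$ and
\[
\Theta(t,E(t))\le\phi_\eps(E^0)+\eta\quad\text{for }t<t_*,\qquad\theta(t_*)\le\phi_\eps(E^0)+\frac{\eta t_*}{2T}.
\]
The empty pair qualifies, and by the continuity of $\theta$ so does the union of any chain. By Zorn's lemma there is a pair that is maximal under extension. As $\phi_\eps\ge-|f|M$, the first inequality implies \eqref{en} and \eqref{tr}. It remains to show that $t_*=T$.

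Suppose that $t_*<T$, and let $F$ minimize $\Theta(t_*,\cdot)$. Comparing with the flow of $X\in\mathcal V_\infty$ gives $|D\phi_\eps(F)[X]|\le\Lambda\eps^{-1}\|X\|_{L^1}$. By the Riesz theorem, $F$ has a Stokes velocity $v_*$. We extend $(E,v)$ by $(F,v_*)$ on $[t_*,t_*+\Delta)$. Let $F^\Delta$ be the image of $F$ under the flow of some $X\in\mathcal V_\infty$ at time $\Delta$. Then
\[
\Theta(t_*+\Delta,F^\Delta)\le\theta(t_*)+\Delta\Big((v_*,v_*-X)_F+\Lambda\eps^{-1}\|v_*-X\|_{L^1}\Big)+o(\Delta).
\]
If $X$ is close to $v_*$ and then $\Delta$ is small, the extended pair satisfies both inequalities. This contradicts maximality.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main1}]
\emph{Step 1: Compactness.} By \eqref{en}, $\En_\eps(E_\eps(t))$ is bounded uniformly in $t$, and $D_\eps=\|v_\eps\|^2_{E_\eps}$ is bounded in $L^1(0,T)$. The functions $\tilde h_\eps(t)=H/\eps$ of Lemma \ref{lip} are bounded in $H^1(S)$. By \eqref{tr} and Lemmas \ref{lip}(iv) and \ref{flux},
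\[
\Big|\int_S(\tilde h_\eps(t)-\tilde h_\eps(t'))\xi\Big|\le C\big(|t-t'|^{1/2}+\eta_\eps+\eps^{3/2}\big)\|\xi\|_{C^2}.
\]
On bounded subsets of $H^1(S)$, convergence in the dual of $C^2$ is equivalent to uniform convergence. The Arzel\`a-Ascoli argument therefore gives a subsequence and $h\in C([0,T]\times\bar S)$ with $\tilde h_\eps(t)\to h(t)$ uniformly for every $t<T$. Hence $E_\eps(t)\to h(t)$, and $h(0)=h_0$ by \eqref{tr}.

\emph{Step 2: The defects.} The functions $\omega^\eps(t)=\phi_\eps(E_\eps(t))-\phi_0(h(t))$ are bounded, and $\liminf\omega^\eps(t)\ge0$ by \eqref{liminf}. Along a further subsequence, $\omega^\eps\overset*\rightharpoonup\omega_1\ge0$ in $L^\infty$ and $D_\eps\,dt\overset*\rightharpoonup\mathfrak m$ as measures on $[0,T]$.

For a.e.\ $t$ and all $\lambda\in\N\cup\{0\}$ we claim that
\begin{equation}\label{pointwise}
\liminf_{\eps\to0}\big(\lambda\omega^\eps(t)+D_\eps(t)\big)\ge\mathcal D(h(t))+\mathcal Y_\lambda(h(t)).
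\end{equation}
Indeed, the lower limit is finite for a.e.\ $t$ by Fatou's lemma. We apply Theorem \ref{static} along a $t$-dependent subsequence which attains it and satisfies \eqref{standing}. This gives \eqref{pointwise} and $h(t)\in H^3_{\rm loc}(\{h(t)>0\})$.

Write the density of the absolutely continuous part of $\mathfrak m$ as $\mathcal D(h)+\omega_2$. We multiply \eqref{pointwise} by nonnegative continuous functions of $t$ and use Fatou's lemma. This gives $\lambda\omega_1+\omega_2\ge\mathcal Y_\lambda(h)$ a.e., which is Definition \ref{weak}(iii). The case $\lambda=0$ shows that $\omega_2\ge0$. Property (ii) is the weak limit of \eqref{en}.

\emph{Step 3: The equation.} Fix $\xi\in C^2(\bar S)$, and put
\[
j_\eps(t)=\frac1\eps\int_{E_\eps(t)}v_{\eps,1}\xi',\qquad j(t)=\int_SJ[h(t)]\xi' .
\]
Then $|j_\eps|\le CD_\eps^{1/2}$ by Lemma \ref{flux}, and $j\in L^2(0,T)$ by Step 2. For each $K>0$, Theorem \ref{static}(iii) shows that $|j_\eps-j|1_{\{D_\eps\le K\}}\to0$ a.e., and hence in $L^1$. The set $\{D_\eps>K\}$ has measure at most $C/K$ and contributes at most $CK^{-1/2}$. Thus $j_\eps\to j$ in $L^1(0,T)$, and Definition \ref{weak}(i) follows from \eqref{tr}.
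\end{proof}

\subsection{Relative energy and weak-strong uniqueness}

Let $\bar h$ be a regular droplet. A dot denotes $\partial_t+\bar u\partial_y$. We abbreviate
\[
k(h)=(b+h/3)^{-1},\quad\bar g=\bar h\bar h'',\quad\bar\Sigma=\Sigma[\bar h],\quad\beta=\bar u',\quad\vartheta=\bar h\beta' .
\]
Note that $\bar h$ is comparable to the distance from $\{x_-,x_+\}$, uniformly in $t$.

\begin{lemma}[Properties of regular droplets]\label{reg}
The functions $\bar g$ and $\bar\Sigma$ are continuous on $\bar{\mathcal O}$ and vanish at $x_\pm$. We have $|\bar\Sigma|+|\Sd|\le C\bar h$ and $|\vartheta|+|\bar h\vartheta'|\le C$. Moreover,
\begin{gather}
\bar\Sigma'=k(\bar h)\bar u-f\bar h,\qquad\Sd=2\beta\bar h'^2-4\beta\bar g-(\vartheta\bar h)',\label{Sdot}\\
\frac d{dt}\int2\bar g\,dy=\int\Sd\,dy,\qquad\frac d{dt}\phi_0(\bar h)=-\mathcal D(\bar h).\label{Gdot}
\end{gather}
\end{lemma}

\begin{proof}
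The first identity in \eqref{Sdot} is the definition of $\bar u$. Hence $\bar\Sigma'$ is bounded, so $\bar\Sigma$ and $\bar g$ extend continuously to $\bar{\mathcal O}$. If $\bar g(x_\pm)\ne0$, then $\bar h'$ would be unbounded. Thus $\bar g=\bar\Sigma=0$ at $x_\pm$.

Since $\dot{\bar h}=-\beta\bar h$, the function $\bar\Sigma'$ has a bounded material derivative. Differentiating $\bar\Sigma=\int_{x_\pm}^y\bar\Sigma'$ along the flow of $\bar u$ gives $|\Sd|\le C\bar h$. We also find
\[
(\bar h')^{\displaystyle\cdot}=-2\beta\bar h'-\vartheta,\qquad(\bar h'')^{\displaystyle\cdot}=-3\beta\bar h''-3\beta'\bar h'-\beta''\bar h,
\]
which yields the second identity in \eqref{Sdot}. It shows that $\vartheta\bar h=\beta'\bar h^2$ is Lipschitz in $y$. This function vanishes at $x_\pm$, as $\beta$ is bounded. The bounds on $\vartheta$ follow.

The first identity in \eqref{Gdot} follows by differentiating $\int\bar g=-\int\bar h'^2$ and using $\int\vartheta\bar h'=-\int\beta(\bar h'^2+\bar g)$. Since $\En_0(\bar h)=\int(\bar\Sigma-2\bar g)$, we then get $\frac d{dt}\En_0(\bar h)=\int\beta\bar\Sigma=-\int\bar u\bar\Sigma'$. By \eqref{Sdot}, this is the second identity.
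\end{proof}

We now fix a time. Let $h\in\mathscr S_0\cap H^3_{\rm loc}(P)$ with $\|h\|_{H^1}\le C$, let $\Sigma\in\mathcal A(h)$, and put $K=1+\|\Sigma'\|_{L^2}$. We define $Y:\bar S\to[x_-,x_+]$ by
\[
\int_{x_-}^{Y(x)}\bar h\,dy=\mathcal M(x):=\int_0^xh .
\]
The map $Y$ is continuous and nondecreasing. It is $C^1$ on the interval $\{0<\mathcal M<M\}$ and constant on either side of it, hence absolutely continuous.

\emph{In integrals with respect to $x$, all functions derived from $\bar h$ are evaluated at $Y(x)$.} We set $q=Y'$, so that $h=\bar hq$, and $\rho=1_P(h'-\bar h')$. Then
\begin{equation}\label{qx}
\bar hq'=h'-\bar h'q^2=\rho+\bar h'(1-q^2)\qquad\text{on }P .
\end{equation}
We introduce
\[
\Hr=\int_P\big(\rho^2+(1-q)^2\big)dx,\qquad\mathcal I=\int_S\bar h(1-q)^2dx,\qquad L=\int_S(x-Y)^2q\,dx,
\]
and the relative energy
\[
F=\En_0(h)-\int_S\bar\Sigma\,dx+\int2\bar g\,dy .
\]
We write $c_*$ for any quantity that depends on $t$ and $\bar h$ but not on $h$ or $\Sigma$. Every integral $\int_SA(Y)q\,dx=\int A\,dy$ is of this kind.

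\begin{lemma}[Properties of the relative energy]\label{rel}\
\begin{itemize}
\item[(i)] $|h'|\le CK^{1/2}$ and $q\le CK^{1/4}$.
\item[(ii)] There are $\delta_*,\Lambda>0$ such that $\|h-\bar h\|_{L^\infty(S)}\le\delta_*$ implies $\Hr+\mathcal I+L\le C(F+\Lambda L)$.
\item[(iii)] $\int_P\Sigma\beta q\,dx=\int_P\Sd\,dx+c_*+O(K\Hr)$.
\end{itemize}
\end{lemma}

\begin{proof}
\emph{Step 1: Proof of (i).} Suppose that $h'^2>\alpha^2+2\|\Sigma\|_\infty$ at a point of $P$, say with $h'>0$. Then $hh''>0$ there, and both inequalities persist to the right. So $h$ cannot return to zero, which is impossible. Hence $h'^2\le\alpha^2+2\|\Sigma\|_\infty$.

Integration by parts gives $\int h\Sigma=\frac{\alpha^2}2M-\frac52\int hh'^2$, and therefore $\|\Sigma\|_\infty\le CK$. Finally,
\[
h^2\le2\|h'\|_\infty\min\{\mathcal M,M-\mathcal M\}\le C\|h'\|_\infty\bar h(Y)^2 .
\]
This proves (i).

Let $A=A(y)$ be smooth with $A$ and $\bar hA'$ bounded, and let $\Phi\in C^1(\R)$. We integrate the derivative of $(A\bar h)(Y)\Phi(q)$ over $\{0<\mathcal M<M\}$. The boundary terms vanish by (i), and $q=q'=0$ a.e.\ outside $P$. By \eqref{qx} we get
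\begin{equation}\label{ibp}
\int_PA\Phi'(q)\rho\,dx=\int_P\Big(A\bar h'\Phi'(q)(q^2-1)-(A\bar h)'q\Phi(q)\Big)dx .
\end{equation}

\emph{Step 2: Coercivity up to $\mathcal I$.} We have $\int h'\bar h'\,dx=-\int\bar gq^2dx$ and $\frac12\bar h'^2=\frac12\alpha^2+\bar g-\bar\Sigma$. Expanding $\rho^2$ therefore gives
\begin{equation}\label{Fquad}
F=\frac12\int_P\rho^2dx-\int_P\bar g(1-q)^2dx-\int_{S\setminus P}\bar\Sigma\,dx .
\end{equation}
Write $I_\delta=[x_-+\delta,x_+-\delta]$. Fix $\delta_0$ such that $|\bar h'|\ge\alpha/2$ and $\bar h'^2\ge\bar g$ on $(x_-,x_+)\setminus I_{3\delta_0}$. Given $\delta\le\delta_0$, we choose $\delta_*$ so small that $h>0$ and $|Y-x|<\delta$ on $I_\delta$, and that $\frac12\le q\le2$ wherever $Y\in I_{2\delta}$.

With $A=\bar h'$ and $\Phi=\frac12(q-1)^2$, \eqref{ibp} becomes the Hardy-type identity
\[
\int_P\bar h'(q-1)\rho\,dx=\int_P(q-1)^2\Big(\bar h'^2+\tfrac12(\bar h'^2-\bar g)q\Big)dx .
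\]
The bracket is at least $\alpha^2/4$ where $Y\notin I_{3\delta_0}$, and it is bounded elsewhere. Hence $\Hr\le C\int\rho^2+C\mathcal I$. Moreover, $|\bar\Sigma|\le C\bar h$, and $|\bar g|\le\eta+C_\eta\bar h$ for every $\eta>0$. Thus \eqref{Fquad} yields
\begin{equation}\label{garding}
F\ge C^{-1}\Hr-C\mathcal I,
\end{equation}
with $C$ independent of $\delta$.

\emph{Step 3: Proof of (ii).} By \eqref{garding}, it suffices to show
\begin{equation}\label{interp}
\mathcal I\le C\delta\Hr+C_\delta(\Hr L)^{1/2}
\end{equation}
and then to fix $\delta$ small. The set $P\cap\{Y\notin I_{3\delta}\}$ contributes at most $C\delta\Hr$ to $\mathcal I$. Let $A\ge0$ be a cutoff supported in $I_{2\delta}$ and equal to $1$ on $I_{3\delta}$. Since $1-q=(x-Y)'$, \eqref{qx} gives
\[
\int_SA(1-q)^2dx=-\int_S(x-Y)\big(A'q(1-q)-Aq'\big)dx\le C_\delta(\Hr L)^{1/2}.
\]

It remains to treat the zeros of $h$, which lie outside $I_\delta$. Let $x_0$ be the largest zero below $x_-+\delta$, and let $P_0=P\cap(0,x_0)$. Then $\int_{P_0}\rho\,dx=-\int_{P_0}\bar h'\,dx\le-\frac\alpha2|P_0|$. Hence $|P_0|\le C\Hr$, and $r:=\int_0^{x_0}q\le C\Hr$. As $x_0\le Y+\delta$, we obtain
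\[
\int_0^{x_0}\bar h\,dx\le C\int_0^{x_0}(Y-x_-)\,dx=C\int_0^{x_0}(x_0-x)q\,dx\le C\big(\delta r+(rL)^{1/2}\big).
\]
The right end is treated in the same way, and \eqref{interp} follows.

\emph{Step 4: Proof of (iii).} By \eqref{qx}, the $x$-derivative of $\beta qh=\beta\bar hq^2$ is $(\vartheta-\beta\bar h')q^3+2\beta qh'$. Integrating by parts on the components of $P$, we get
\[
-\int_P\Sigma\beta q\,dx=\int_P\Big(\tfrac52\beta qh'^2+(\vartheta-\beta\bar h')q^3h'\Big)dx+c_* .
\]
We insert $h'=\bar h'+\rho$ and put $A=4\beta\bar h'+\vartheta$. By (i), the right-hand side equals
\[
\int_P\Big((\vartheta-\beta\bar h')\bar h'q^3+Aq\rho\Big)dx+c_*+O(K\Hr).
\]
By Lemma \ref{reg} we may use \eqref{ibp} with this $A$ and $\Phi=\frac12(q^2-1)$. It gives
\[
\int_PAq\rho\,dx=\int_P\tfrac12(A\bar h'-A'\bar h)(q^3-q)\,dx .
\]
The total coefficient of $q^3$ is therefore $\beta\bar h'^2-2\beta\bar g-\frac12(\vartheta\bar h)'$, which is $\frac12\Sd$ by \eqref{Sdot}. Since $q^3=3q-2+(q+2)(q-1)^2$, we obtain (iii).
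\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
By continuity in time, it suffices to prove $h=\bar h$ on any interval $[0,t_1]$ on which $\|h-\bar h\|_{L^\infty(S)}\le\delta_*$. Let $u=J[h]/h$ on $P$ and $u=0$ elsewhere. Then $\mathcal D(h)=\int k(h)u^2$, and $k(h)u=\Sigma'+fh$ on $P$ for every $\Sigma\in\mathcal A(h)$.

Let $\lambda\in\N$, to be fixed below. By Definition \ref{weak}(iii), for a.e.\ $t$ all $\Sigma$ that almost attain $\mathcal Y_\lambda(h(t))$ satisfy
\[
K\le K_\lambda(t):=C\big(1+\mathcal D(h)+\lambda\omega_1+\omega_2\big)^{1/2},\qquad K_\lambda\in L^2(0,T).
\]
All estimates involving $\Sigma$ are made at fixed $t$, so no measurable selection is needed.

\emph{Step 1: Evolution of $F$ and $L$.} Definition \ref{weak}(i) gives $\partial_t\mathcal M=-hu$. By Lemma \ref{rel}(i), $uq$ is integrable in space and time. We apply the chain rule with $\mathcal M$ truncated to $[\frac1j,M-\frac1j]$ and let $j\to\infty$. This yields
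\[
\partial_tY=\bar u-uq,\qquad\frac d{dt}\int_S\bar\Sigma\,dx=\int_S(\Sd-\bar\Sigma'qu)\,dx .
\]
We have $F(0)=L(0)=0$. Definition \ref{weak}(i),(ii), \eqref{Sdot}, and \eqref{Gdot} imply, for a.e.\ $t$,
\begin{equation}\label{Fev}
F(t)+\omega_1(t)\le\int_0^t(\mathcal R-\omega_2),
\end{equation}
where
\[
\mathcal R=\int_P\big(k(\bar h)\bar uqu-k(h)u^2\big)dx-\int_S\Sd\,dx+\int\Sd\,dy .
\]
Next, $L=\int_S(x-Y)^2dx-\frac13\big((1-x_+)^3+x_-^3\big)$. We differentiate this in time and write the boundary terms as the integral of $\partial_x\big((x-Y)^2\bar u(Y)\big)$. For every $\eta>0$ we find
\begin{equation}\label{Lev}
\frac{dL}{dt}=\int_S\big(2(x-Y)(u-\bar u)+\beta(x-Y)^2\big)q\,dx\le\eta\int_P(u-\bar u)^2dx+C_\eta KL .
\end{equation}

\emph{Step 2: Cancellation of the linear terms.} We write
\[
k(\bar h)\bar uqu-k(h)u^2=-(u-\bar u)\big(k(h)u-k(\bar h)\bar uq\big)-k(h)u\bar u+k(\bar h)\bar u^2q .
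\]
The last term integrates to $c_*$. For the middle term,
\[
-\int_Pk(h)u\bar u\,dx=\int_P\Sigma\beta q\,dx+\int_{S\setminus P}\Sigma'\bar u\,dx-\big[\Sigma\bar u(Y)\big]_0^1+c_* .
\]
By Lemma \ref{rel}(iii) we arrive at
\begin{equation}\label{R}
\begin{split}
\mathcal R={}&-\int_P(u-\bar u)\big(k(h)u-k(\bar h)\bar uq\big)dx+\int_{S\setminus P}(\Sigma'\bar u-\Sd)\,dx\\
&-\big[\Sigma\bar u(Y)\big]_0^1+O(K\Hr)+c_* .
\end{split}
\end{equation}
This holds for every pair $(h,\Sigma)$ as in Lemma \ref{rel}. For $h=\bar h(t)$, with $\bar\Sigma$ extended by zero, $\mathcal R$ and all terms other than $c_*$ vanish. Hence $c_*=0$.

\emph{Step 3: Estimate of $\mathcal R$.} Let $D_1=\int_P(u-\bar u)^2dx$ and $D_2=\int_{\{h=0\}}\Sigma'^2$. The function $k(h)$ is bounded away from zero, and $|k(\bar hq)-k(\bar h)q|\le C|1-q|$. So the first term in \eqref{R} is at most $-C^{-1}D_1+C\Hr$. By Lemma \ref{reg}, $\int_{S\setminus P}|\Sd|\,dx\le C\mathcal I$. Since $\Sigma'=0$ a.e.\ on $\{\Sigma=0\}$,
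\begin{equation}\label{hidden}
\int_{S\setminus P}|\Sigma'|\le\eta D_2+C_\eta|N_\Sigma| .
\end{equation}
We claim that
\begin{equation}\label{bdry}
|\Sigma(0)|+|\Sigma(1)|\le\eta(D_1+D_2)+C_\eta\big(|N_\Sigma|+\Hr+L\big).
\end{equation}
Let $S_0=(0,\frac12\min_tx_-)$. On $S_0$ the function $|x-Y|$ is bounded below. As $1\le2(1-q)^2+2q$, it follows that $|P\cap S_0|\le C(\Hr+L)$.

If $\Sigma$ has a zero in $S_0$, then $|\Sigma(0)|\le\int_{S_0}|\Sigma'|$. We then use \eqref{hidden}, together with $|\Sigma'|\le C(1+|u-\bar u|)$ on $P$. If $\Sigma$ has no zero in $S_0$, then $|N_\Sigma|+|P\cap S_0|\ge|S_0|$. In this case we use $|\Sigma(0)|\le CK\le\eta(D_1+D_2)+C_\eta$. The value $\Sigma(1)$ is treated in the same way, and \eqref{bdry} follows.

\emph{Step 4: Conclusion.} We combine \eqref{Lev}--\eqref{bdry}, choosing first $\eta$ small and then $\lambda$ large. This gives
\[
\mathcal R+\Lambda\frac{dL}{dt}\le\lambda\frac{\alpha^2}2|N_\Sigma|+bD_2+CK(\Hr+\mathcal I+L).
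\]
We let $\Sigma$ run through a minimizing sequence for $\mathcal Y_\lambda(h(t))$ and use Definition \ref{weak}(iii). The term $\omega_2$ cancels with the one in \eqref{Fev}. By Lemma \ref{rel}(ii), the bounded function $G=F+\Lambda L+\omega_1$ is nonnegative and satisfies $G(t)\le C\int_0^tK_\lambda G$ for a.e.\ $t\le t_1$.

By Gronwall's lemma, $G=0$ a.e., and hence $L=0$. Thus $Y(x)=x$ and $q=1$ on $P$, so $h=\bar h$ on $P$. As the two masses agree, $h=\bar h$ on $S$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
By Theorems \ref{main1} and \ref{main2}, the whole family converges to $\bar h$. From \eqref{en}, \eqref{pointwise}, Fatou's lemma, and \eqref{Gdot} we get, for every $t<T$,
\[
\limsup_{\eps\to0}\phi_\eps(E_\eps(t))\le\phi_0(\bar h(0))-\int_0^t\mathcal D(\bar h)=\phi_0(\bar h(t)).
\]
Together with \eqref{liminf}, this proves the convergence of the energies. Lemma \ref{lip}(iii) then gives $\limsup|S_{E_\eps(t)}|\le x_+(t)-x_-(t)$. For small $\eps$ the set $Z$ avoids any given compact subset of $(x_-(t),x_+(t))$. So Lemma \ref{lip}(v) gives $|(x_-(t),x_+(t))\setminus S_{E_\eps(t)}|\to0$, and the wetted sets converge.
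\end{proof}

\end{document}
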